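# A prime number theorem for substitutions that are neither Pisot nor Salem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every orbit of a primitive substitution subshift has a limiting distribution along the primes, provided the Perron eigenvalue is neither a Pisot nor a Salem number. No irreducibility or total ergodicity is assumed.

## 1 Introduction

This paper concerns the values of a substitutive sequence at the prime numbers. Does each letter appear there with a frequency? Drmota, Müllner and Spiegelhofer [DMS] point out that this is open for general morphic sequences. We answer the question for all primitive substitutions whose Perron eigenvalue is neither Pisot nor Salem. The Pisot and Salem cases are not treated here.

The answer is known for several classes. For Sturmian sequences it follows from Vinogradov's theorem. Mauduit and Rivat [MR] treated the sum of digits, and Müllner [Mü] the primitive automatic sequences (see also [ADM]). The Zeckendorf sum of digits is the subject of [DMS]. Chang and Verwee [CV] treat Pisot fixed points that code a toral rotation. Bourgain [B] obtained a prime number theorem for certain rank-one systems and exchanges of three intervals. These proofs read the digits on a rotation, or use long repetitions. Neither is available for our substitutions in general.

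Our main tool is the fact that every scale carries a bounded number of tiles and return words. We use it to estimate bilinear sums in the range required by the sieve of Duke, Friedlander and Iwaniec [DFI]. If the sequence read along the multiples of $m$ correlates with the sequence read along the multiples of $m'$, then the pair must often return to the same configuration. After a return, one of the two sequences may change its continuation while the other does not. This produces many almost orthogonal words correlated with a single word, which is impossible.

Comparing two orbits that separate in only one coordinate is a classical idea in the theory of joinings [JRS, Ra]. We also use the Erdős–Kahane argument in the form given for substitutions in [BS], the combination of a mean square bound with Fourier decay from [S1], and Shmerkin's inverse theorem [S2].

Section 2 gives the definitions and the statement. Section 3 treats arithmetic progressions. Section 4 shows that two translates of a tiling separate, and Section 5 deduces a bound for correlations. The bilinear sums are estimated in Section 6 and the theorem is proved in Section 7. Some questions close the paper.

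## 2 Definitions, notations

### 2.1 Substitutions

Let $\sigma$ be a primitive substitution on an alphabet $\mathcal A$, with matrix $A$ and Perron eigenvalue $\lambda$. Let $(X,T)$ be its subshift and $\mu$ the unique invariant probability (see [Q]). Throughout, **$\lambda$ has a conjugate $\lambda_2\ne\lambda$ with $|\lambda_2|>1$**. This means that $\lambda$ is neither Pisot nor Salem, and it makes $X$ aperiodic.

**Theorem 1.** *There is an integer $W\ge1$ such that, for every $\omega\in X$ and every continuous $f$,*
$$\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^p\omega)=\lim_{N\to\infty}\frac{W}{\varphi(W)N}\sum_{n\le N,\ (n,W)=1}f(T^n\omega).$$
*Both limits exist. If $(X,T,\mu)$ is totally ergodic, they equal $\int f\,d\mu$.*

The assertions about the right-hand side follow from the continuity of eigenfunctions [H] and the uniform Wiener–Wintner theorem [Ro]. The theorem gives frequencies along the primes for every word in a coding of a fixed point of $\sigma$. Images under non-erasing morphisms reduce to this case by [D].

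Replacing $\sigma$ by a power, we assume that no quotient of two distinct non-zero eigenvalues of $A$ is a root of unity. The letters $c,C$ denote positive constants and $\rho$ a constant in $(0,1)$. They may change from line to line and never depend on $\omega$. We put $e(\theta)=e^{2\pi i\theta}$.

### 2.2 Tiles

By recognizability [Mo], $\omega$ is cut in a unique way into words $\sigma^j(a)$. The corresponding intervals of $\mathbb Z$ are the *$j$-tiles*, and $a$ is the *type*. They are nested and have length $\asymp\lambda^j$. Let $h_j(x)$ be the position of $x\in\mathbb Z$ in its $j$-tile.

Fix a large $C_0$. Let $Y_j(x)$ be the pattern of the $j$-tiles meeting $[x-C_0\lambda^j,x+C_0\lambda^j]$, with their types and their positions relative to $x$. It takes $O(\lambda^j)$ values, each with frequency $\asymp\lambda^{-j}$. Given $Y_j(x)$, the pattern $Y_{j+1}(x)$ has $O(1)$ possible values.

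We write $F(x)$ for $F(T^x\omega)$. A function has *level $j$* if it depends only on $h_j(x)$ and on the type of the $j$-tile of $x$. Such functions, with $j$ varying, are dense in $L^2(\mu)$. We write $\|F\|$ for the $L^2$ norm and $\nu_F$ for the spectral measure.

### 2.3 Lengths and profiles

We identify a word with its vector in $\mathbb Z^{\mathcal A}$ and extend $\ell_j(w)=|\sigma^j(w)|$ linearly. Let $\Lambda$ be the quotient of $\mathbb Z^{\mathcal A}$ by the vectors killed by all $\ell_j$ with $j$ large. The matrix $A$ acts injectively on $\Lambda$. For $v\in\Lambda\otimes\mathbb C$, let $v_\alpha$ be its component in the generalized eigenspace of $\alpha$. Put $v^u=\sum_{1<|\alpha|<\lambda}v_\alpha$. We have
$$\ell_j(v)=\lambda^je_1(v)+O(\lambda^{(1-c)j}\|v\|),\tag{1}$$
where $e_1$ has coefficients in $\mathbb Q(\lambda)$ and is positive on letters. Let $e_2$ be the conjugate form belonging to $\lambda_2$. On $\Lambda$, the forms $e_1$ and $e_2$ determine each other.

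We often use *Liouville's inequality*: a non-zero element of $\mathbb Q(\lambda)$ with bounded denominator and conjugates at most $H\geq2$ has modulus $\gg H^{-C}$.

**Lemma 2.** *Let $|\alpha|>1$ and let $j$ be large. If $v\in\Lambda$, $\|v\|\le e^{\sqrt j}$ and $\ell_j(v_\alpha)\neq0$, then $|\ell_j(v)|\ge|\alpha|^{j/2}$.*

*Proof.* Write $\ell_j(v)=\sum_\beta b_\beta\beta^j$ and discard the zero terms. The $b_\beta$ lie in a fixed number field, with bounded denominators and conjugates at most $e^{o(j)}$. Let $S$ consist of the infinite places and those dividing an eigenvalue.

Evertse's theorem [E, Theorem 2] concerns algebraic integers $x_i$ of a fixed field with no vanishing subsum. It states that, for $w\in S$ and $\eta>0$,
$$\Big|\sum_i x_i\Big|_w\prod_i\prod_{w'\in S}|x_i|_{w'}\gg_\eta\max_i|x_i|_w\cdot H^{-\eta},$$
where $H$ is the largest modulus of a conjugate of an $x_i$. So any family of our terms without vanishing subsum has a sum at least $e^{-o(j)}$ times its largest term, at each place of $S$.

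Suppose there is a minimal vanishing subsum, and apply this after removing any one of its terms. Its eigenvalues then have equal absolute values at all places. Their quotients are roots of unity, which is excluded. So the bound applies to the whole sum. ∎

The *profile* of a word $w$ is the continuous function $\Phi_w$ on $[0,e_1(w)]$ given by
$$\Phi_w(\lambda^{-n}e_1(w'))=A^{-n}(w')^u\qquad\text{for each prefix } w' \text{ of }\sigma^n(w).$$
It exists because $A^{-1}$ contracts the space of the $v^u$. Such functions go back to [DT].

**Lemma 3.** *Let $\phi$ be a function on $[0,h]$, with $h>0$. The number of $z$ such that $e_2\Phi_w(z+\cdot)-\phi$ is constant on $[0,h]$ is bounded in terms of $w$ and $h$.*

*Proof.* The function $e_2\Phi_w$ has increments $\lambda_2^{-n}e_2(a)\ne0$ on intervals of length $\lambda^{-n}e_1(a)$. So it is affine on no interval. By compactness, its restrictions to intervals of length $h$ stay at a positive distance from the affine functions. If $z$ and $z+s$ both have the stated property, then $e_2\Phi_w(\cdot+s)-e_2\Phi_w$ is constant on $[z,z+h]$. By uniform continuity, $s$ cannot be small. ∎

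### 2.4 Return words

A *return word* is here a non-empty word $r$ such that $r$ followed by its first letter occurs in $X$. The return words generate an $A$-invariant subgroup of $\mathbb Z^{\mathcal A}$. Let $\Gamma$ be its intersection with the kernel of $P_\lambda(A)$, where $P_\lambda$ is the minimal polynomial of $\lambda$. Since $e_1$ is positive on return words and $\lambda$ is simple, $\Gamma$ has rank $\deg\lambda$.

Write $\ell_j(\Gamma)=g_j\mathbb Z$. Then $g_j$ divides $g_0\,\mathrm{Norm}(\lambda)^j$. Let $W$ be the product of the primes dividing $g_0\,\mathrm{Norm}(\lambda)$. Let $\mathcal E\subset\mathbb R/\mathbb Z$ be the set of rationals whose denominator divides a power of $W$.

For $\theta\in\mathbb R/\mathbb Z$, put $\xi_j(\theta)=\theta\ell_j|_\Gamma\in\mathrm{Hom}(\Gamma,\mathbb R/\mathbb Z)$. Thus $\xi_{j+1}=\xi_j\circ A$, and $\xi_j(\theta)=0$ implies $\theta\in\mathcal E$. Fix a small $\epsilon_0$. The level $j$ is *active* for $\theta$ if $\xi_j(\theta)$ is at distance more than $\epsilon_0$ from $0$. Let $a(\theta;i,j)$ be the number of active levels in $[i,j)$.

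## 3 Arithmetic progressions

Let $F$ have level $j_0$. For $j\ge j_0$, let $w_a$ be its restriction to a $j$-tile of type $a$, translated to start at $0$. Put
$$\Pi_j(\theta)=\max_a\frac{|\widehat w_a(\theta)|}{\lambda^je_1(a)},\qquad R_{i,j}(\theta)=\lambda^{i-j}\max_{a,b}\Big|\sum_se(\theta s)\Big|.$$
Here $s$ runs over the starting points of the $i$-tiles of type $b$ in a $j$-tile of type $a$.

**Lemma 4.** *Let $j_0\le i\le j$.*

1. *We have $\Pi_j\ll R_{i,j}\Pi_i$. Moreover $\Pi_j(\theta')\ll\rho^{a(\theta;i,j)}\Pi_i(\theta')$ when $|\theta-\theta'|\ll\lambda^{-j}$.*
2. *For disjoint intervals $I$ of length $\asymp\lambda^{-j}$, we have $\sum_I\sup_I\Pi_j^2\ll\|F\|^2$. If they all meet one interval of length $O(\lambda^{-i})$, then $\sum_I\sup_IR_{i,j}^2\ll1$.*
3. *If $I$ is an open interval of length $O(\lambda^{-i})$, then $\nu_F(I)\ll\sup_I\Pi_i^2$.*

*Proof.* The first inequality is clear. The weights $\lambda^je_1(a)$ add over subtiles, so $\Pi_j$ is non-increasing.

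Suppose $l\le j-C$ is active for $\theta$. Then some return word $r$, from a fixed finite set, has $\theta'\ell_l(r)$ at distance $\gg1$ from the integers. For a fixed $p$, every $(l+p)$-tile contains two $l$-tiles of the same type at distance $\ell_l(r)$. Hence $\Pi_{l+p}(\theta')\le(1-c)\Pi_l(\theta')$, which gives 1.

Claim 2 is the large sieve inequality, since the points $s$ are $c\lambda^i$-separated. Claim 3 follows from 1 and 2, because $\nu_F$ is the weak limit of $|\widehat w_a|^2d\theta/\ell_j(a)$. ∎

A fraction is *admissible of height $q$* if it equals $a/q+b/W$ with $q>1$ and $(q,aW)=1$.

**Lemma 5.**

1. *For every $\eta>0$ there is $\eta'>0$ such that $\{\theta:a(\theta;0,j)\le\eta'j\}$ is covered by $O(\lambda^{\eta j})$ intervals of length $\lambda^{-j}$.*
2. *Let $Q\geq2$ and $k=\lceil C\log Q\rceil$ with $C$ large. Every rational $\theta\notin\mathcal E$ with denominator at most $QW$ has $a(\theta;i,i+k)\ge1$. For each $i$, only $O(Q^{1/4})$ admissible fractions of height at most $Q$ have $a(\theta;i,i+k)\le ck$.*

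*Proof.* Lift $\xi_l$ to a nearest representative $\tilde\xi_l$. The digits $\tilde\xi_l\circ A-\tilde\xi_{l+1}$ lie in a finite set. They vanish when $l$ and $l+1$ are both inactive. So a small proportion of active levels leaves only $O(e^{\eta k})$ digit sequences of length $k$, with $\eta$ small.

If two frequencies have the same digits, the difference of their lifts evolves linearly and stays bounded. Its Perron coordinate at the initial level is therefore $O(\lambda^{-k})$. Starting at level $0$, and recording also the integer part of $\theta\ell_0$, this gives 1. For rationals as in 2, Liouville's inequality shows that the digits determine $\xi_i(\theta)$, hence $\theta$ modulo $\mathcal E$. This gives 2. ∎

An integer is *$y$-rough* if it has no prime factor below $y$.

**Proposition 6.** *Let $\epsilon,B>0$ and let $N$ be large. The sums are over $n\in(N,2N]$.*

1. *For a fixed function $f$ of finite level,*
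$$\sum_{d\le N^{1/2-\epsilon},\,(d,W)=1}\Big|\sum_{(n,W)=1,\ d\mid n}f(n)-\frac1d\sum_{(n,W)=1}f(n)\Big|\ll N(\log N)^{-B}.$$
2. *If $G\ge0$ depends only on $Y_j$, with $\lambda^j\le N^{1-\epsilon}$, then the sum of $G(n)$ over $N^\epsilon$-rough $n$ is $\ll\epsilon^{-1}\big(\int G\,d\mu\big)N/\log N$.*

*Proof.* We first show that, if $j\le(1-\epsilon)J$ and $c_0$ is a small constant,
$$\sum_{q\le\lambda^{c_0\epsilon J}}\frac1q\sum_{\theta\text{ of height }q}\rho^{a(\theta;j,J)}\ll e^{-c\sqrt J}.\tag{2}$$
For $q\in(Q/2,Q]$, cut $[j,J)$ into windows of length $k$ as in Lemma 5. At most $O(Q^{1/4})$ fractions have at most $ck$ active levels in half of the windows. They contribute $\ll Q^{-3/4}\rho^{c\epsilon J/\log Q}$. The other fractions contribute $\ll Q\rho^{c\epsilon J}$. This proves (2).

For 2, bound $G$ by a function of level $j$ with comparable mean. Cover $(N,2N]$ by $O(1)$ tiles of length $\asymp N$. Apply an upper bound sieve of level $N^{c\epsilon}$ with the primes not dividing $W$. Lemma 4 and (2) control the remainder.

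For 1, cut $(N,2N]$ into $O(\log N)$ tiles. Those shorter than $N^{1-\epsilon/10}$ are negligible by the divisor bound. For a remaining tile, of level $J$, it suffices to bound $\sum_qq^{-1}\sum_\theta\Pi_J(\theta)$. By (2) we may take $q\asymp Q$ with $\lambda^{c_0J/2}\le Q\le N^{1/2-\epsilon}$. By Lemma 5(1), the fractions with $a(\theta;0,J)\le\eta'J$ are negligible for a small $\eta'$.

Cut each half of $[j_0,J]$ into $O(1/\epsilon)$ windows of length at most $\epsilon J/4$. Every other fraction has $\gg J$ active levels in some window $[i,i']$. If this window is in the lower half, then
$$\Pi_J\ll N^{-c}\,R_{J/2,J}\cdot\big(R_{i',J/2}R_{j_0,i}\big).$$
The upper half is symmetric. Each of the two factors is bounded by $O(1)$ sums $S^{-1}|\sum e(\theta s)|$ over $O(S)$ distinct integers $s\ll N$, with $S\ge Q$. By orthogonality and the divisor bound, such a sum has total square $\ll QN^{o(1)}$ over the fractions with denominator $qW$, $q\asymp Q$. Cauchy–Schwarz finishes the proof. ∎

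## 4 Two translates of a tiling separate

Let $j>j'$. Choose $x$ uniformly in a fixed $j$-tile, and independently a random integer $z$. For $0\le t\le j-j'$, let $s_t$ be the starting point of the $(j-t)$-tile of $x$. The *offset* at time $t$ is $y_t=h_{j-t}(s_t+z)$. We consider two situations.

**(a)** We have $j'\le j/2$, and $z$ lies in an interval of length $\lambda^j$. Every interval of length $\lambda^j\exp(-j^{1/3})$ has probability at most $\exp(-j^{1/5})$.

**(b)** We have $z=\ell_j(v)$ with $|z|\le\lambda^j$ and $\|v\|\le e^{Ck}$, and $\Pr(|e_2(v)-\zeta|\le1)\le e^{-k}$ for every $\zeta$. Here $k$ is large in terms of $k'$ and $B$ below, and $j$ is large in terms of $k$ and $j'$.

**Proposition 7.** *There is $\gamma\in(0,1)$ with the following property. Let $k'\le j'/2$, and let $Z$ be covered by $O(\lambda^{\gamma k'})$ intervals of length $\lambda^{j'-k'}$. In both situations, $\Pr(y_{j-j'}\in Z)\ll_B(k')^{-B}$.*

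### 4.1 Splitting times

We may assume $k'$, hence $j'$, large. Let $\mathcal F_t$ be generated by $z$ and the $(j-t)$-tile of $x$. Each subtile has conditional probability $\gg1$. We can write
$$y_t=y^*+\ell_{j-t}(V_t),\qquad V_{t+1}=AV_t+d_t,$$
with $d_t$ in a finite subset of $\Lambda$. In (a) we take $y^*=y_0$ and $V_0=0$. In (b) we take $y^*=0$ and $V_0=v+O(1)$. By (1), the bounded numbers $u_t=y_t/\lambda^{j-t}$ satisfy
$$u_{t+1}=\lambda u_t+e_1(d_t)+O(\lambda^{-c(j-t)}).\tag{3}$$

Fix a large $R$, and then a large $p$. Say that $t$ is *splitting* if two of the values of $e_2(V_{t+p})$ that are possible given $\mathcal F_t$ differ by more than $3R$. Such a difference persists at all later times, since $|\lambda_2|>1$. Let $b[s,t]$ be the number of splitting times in $[s,t]$.

At a splitting time, a given disc of radius $R$ becomes unreachable at time $t$ with probability $\gg1$. Hence
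$$\Pr\big(|e_2(V_t)-\zeta|\le R,\ b[s,t]\ge n\mid\mathcal F_s\big)\ll\rho^n.\tag{4}$$

**Lemma 8.** *Let $L$ be large.*

1. *If $b[t,t+L]\le n$, then $u_t$ lies in a fixed union of $(CL)^{n+1}$ intervals of length $O(\lambda^{-cL})$.*
2. *Suppose two trajectories have the same $y^*$, have no splitting time in $[t,t+L]$, and satisfy $\|V_t-V'_t\|\le e^{cL}$. Then $|e_2(V_t-V'_t)|\le R$.*

*Proof.* Let $\mathcal D$ be the set of $u$ such that $e_2\Phi_a-e_2\Phi_w(u+\cdot)$ is constant, for some letter $a$ and some word $w$ of a fixed large length. It is finite by Lemma 3, and independent of $R$ and $p$.

Let $a$ be the type of the tile of $x$ at time $t$, and $w$ the word of tiles starting with that of $s_t+z$. As $x$ moves in its tile, $\lambda_2^{-p}e_2(V_{t+p})-e_2(V_t)$ approximates $e_2\Phi_a-e_2\Phi_w(u_t+\cdot)$. The error tends to $0$ as $p$ and $j'$ grow. By compactness, at a non-splitting time $u_t=f_t+\delta_t$ with $f_t\in\mathcal D$ and $\delta_t$ as small as we wish. At two consecutive non-splitting times, (3) forces
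$$f_{t+1}=\lambda f_t+e_1(d_t),\qquad\delta_{t+1}=\lambda\delta_t+O(\lambda^{-c(j-t)}).$$

Record the splitting times, the digits next to them, and $f$ at both ends of each non-splitting run. Solving backwards determines $u_t$ up to $O(\lambda^{-cL})$, because $j-t\ge L$. This gives 1.

In 2, the sequence $f_t,f_{t+1},\dots$ repeats a value, so $f_t\in\mathbb Q(\lambda)$. Similarly $f'_t\in\mathbb Q(\lambda)$. By (1), the number $e_1(V_t-V'_t)-(f_t-f'_t)$ is exponentially small in $L$. It vanishes by Liouville's inequality. So $e_2(V_t-V'_t)$ lies in a finite set that does not depend on $R$. ∎

Consider the trajectories that agree up to time $t-cL$. By Liouville's inequality, each interval of Lemma 8(1) allows at most one value of $e_1(V_t)$ among them. With (4), this gives
$$\Pr\big(b[t,t+L]\le n,\ b[t-cL,t]\ge n'\big)\ll(CL)^{n+1}\rho^{n'}.\tag{5}$$
The same holds conditionally on $\mathcal F_{t_0}$, with the intervals truncated at $t_0$.

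### 4.2 Splitting times are frequent

**Lemma 9.** *There are $\kappa\in(0,1/2]$ and $c_*>0$ such that, at any splitting time $t$, we have $\Pr(b[t,t+L]\ge cL^\kappa\mid\mathcal F_t)\ge c_*$.*

*Proof.* The two continuations in the definition of a splitting time each have probability at least some $2c_*$. Say that $(L,n)$ *works* if $b[t,t+L]\ge n$ with conditional probability at least $c_*$, from every splitting time. The pair $(L,1)$ always works.

Suppose $(L,n)$ works with $L$ large. Consider the windows $[t+C^iL,t+C^{i+1}L]$ for $1\le i\le2n_0$. By Lemma 8(2), the two continuations cannot both have a trajectory without splitting in the first half of the same window. So for one continuation there are $n_0$ windows in whose first half every trajectory splits.

From the first splitting time in each of these windows, we get $n$ splitting times with conditional probability at least $c_*$. For $n_0$ large, two of the attempts succeed with probability at least $1/2$. Hence $(C^{2n_0+1}L,2n)$ works, and we iterate. ∎

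**Lemma 10.** *For $t\ge t_0$,*
$$\Pr\big(b[t-L,t]=0,\ b[t_0,t]>(t-t_0)^{\kappa/3}\mid\mathcal F_{t_0}\big)\ll_BL^{-B}.$$

*Proof.* For $u=L,2L,4L,\dots$, the following two facts fail with probability $O(u^{-B})$.

- Let $[s,s']\subset[t-2u,t]$ have length at least $u/(2\log^2u)$, and contain $n$ splitting times. Then the preceding interval of length $c(s'-s)$ contains at most $C(n+\log u)\log u$ of them. This follows from (5).
- If $b[t-u,t]\le u^{\kappa/3}$, then $[t-u,t]$ contains a run without splitting of length $u/(2\log^2u)$. Otherwise it contains $\gg\log^2u$ splitting times more than $\sqrt u$ apart, and the attempt of Lemma 9 with length $\sqrt u$ fails at each of them.

Assume both facts for all these $u$, and suppose $b[t-u,t]\le u^{\kappa/3}$. Start from the run given by the second fact and apply the first $O(\log\log u)$ times. We obtain $b[t-2u,t-u]\le\exp(C(\log\log u)^2)$. If $b[t-L,t]=0$, induction on $u$ now gives $b[t_0,t]\le(t-t_0)^{\kappa/3}$. ∎

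*Proof of Proposition 7.* Put $s=j-j'$ and $k_1=\lfloor ck'\rfloor$. We first bound $\Pr(b[0,t]\le t^{\kappa/3})$ for $t\in[s-k_1,s]$.

In (a), Lemma 8(1) at time $0$ bounds it by $(Cj)^{j^{1/6}+2}\exp(-j^{1/5})$.

In (b), consider the windows $[u,Cu]$ with $u=C^i\sqrt t$ and $i<k$. By Lemma 8(2), the absence of splitting in the first half of one window confines $e_2(V_u)$, hence $e_2(v)$, to a disc of bounded radius. This has probability $O(e^{-k})$. Lemma 9 in each window then gives the bound $O(e^{-ck})$.

Cut $[s-k_1,s]$ into blocks of length $\sqrt{k_1}$. By these bounds and Lemma 10, every block contains a splitting time, except with probability $O((k')^{-B})$.

Next let $t_0$ be a splitting time and $t-t_0$ large. By Lemmas 9 and 10, there is a constant $L$ such that $b[t-L,t]>0$ with conditional probability at least $c_*/2$. Hence, with conditional probability $\gg1$, a positive proportion of the $\sqrt{k_1}$ times after $t_0$ are splitting. Apply this in every third block. It follows that $b[s-k_1,s]\ge ck_1$, except with probability $O((k')^{-B})$.

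Finally, condition on $\mathcal F_{s-k_1}$. By (1) and Liouville's inequality, different values of $e_1(V_s)$ give offsets more than $\lambda^{j'-k'}$ apart. So $y_s\in Z$ allows $O(\lambda^{\gamma k'})$ values of $e_2(V_s)$. We conclude by (4), with $\gamma$ small. ∎

## 5 Correlations

### 5.1 Frequencies with many active levels

Let $U(j,k,r)$ be the set of $\theta$ such that $a(\theta;i,i+r)=0$ for at most $\gamma k/10$ values $i\in[j-k,j)$. Put $H=\lfloor\lambda^j\rfloor$ and $K=\lambda^k$. Let $\psi$ be the Fejér kernel of degree $H$ convolved with the indicator of the $K^{\gamma/10}/H$-neighbourhood of $U(j,k,r)$.

For $F$ of level at most $j-2k$, put $G=\psi(T)F$. We call $G$ the *$(j,k,r)$-part* of $F$. It depends only on $Y_j$, and $\|G\|_\infty\ll H\|F\|_\infty$. It is a sum, over the $j$-tiles, of translates of functions $\tilde w_a$. These are supported in $[-H,CH]$ and have Fourier transform $\psi\widehat w_a$.

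We use Shmerkin's theorem [S2, Theorem 2.1] in the following form. *Given $\epsilon$ and $D_0$, there are $D\ge D_0$ and $\epsilon'>0$ such that the following holds for large $m=nD$. Let $\nu',\nu$ be probabilities on $\mathbb Z/2^m\mathbb Z$ with $\|\nu'*\nu\|_2\ge2^{-\epsilon'm}\|\nu'\|_2$. After a translation, there are a set $\mathcal B$ with $\nu(\mathcal B)\ge2^{-\epsilon m}$ and a set $S\subset[0,n)$ with $D|S|\le\log_2\|\nu'\|_2^{-2}+\epsilon m$ such that, for $s\notin S$, each dyadic interval of generation $sD$ contains at most one interval of generation $(s+1)D$ meeting $\mathcal B$.*

**Lemma 11.** *For each $r$ there is $\eta>0$ such that, for large $k$, the integers $y$ with*
$$H^{-1}\Big|\sum_h\tilde w_a(h)\overline{\tilde w_b(h+y)}\Big|>K^{-\eta}\|F\|^2$$
*are covered by $O(K^\gamma)$ intervals of length $H/K$.*

*Proof.* Take $\|F\|=1$. Choose $\epsilon$ small and $D_0$ large in terms of $r$, then $\eta$ small. Take $m$ with $K\le2^m<2^DK$. Suppose that the inequality holds on an $H/K$-separated set $Z$ with $|Z|\ge K^\gamma$.

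The sum is a Fourier coefficient of the complex measure $\tau=H^{-1}\psi^2\widehat w_a\overline{\widehat w_b}\,d\theta$. Cut the circle into *cells* of length $1/H$. Discard the cells at distance more than $2K^{\gamma/10}/H$ from $U(j,k,r)$. They carry mass $O(K^{-\gamma/10})$.

Group the cells into *bands* $I$ of $2^{m-2}$ consecutive cells. Choose levels $i_s$ with $\lambda^{i_s}\asymp H2^{sD-m}$, and put $E(I)=\sup_I\Pi_{i_0}^2$. Lemma 4 gives $\sum_IE(I)\ll1$ and $|\tau|(I)\ll E(I)$. So for some band, the restriction $\tau_I$ satisfies
$$\sum_{y\in Z}|\widehat\tau_I(y)|\gg K^{-\eta}|Z|E(I).$$
In particular $|\tau|(I)\gg K^{-\eta}E(I)$.

Let $\nu$ be the normalized distribution of $|\tau_I|$ among the cells, viewed on $\mathbb Z/2^m\mathbb Z$. For a fixed $l$, Hölder's inequality and the large sieve applied to $\tau_I^{*l}$ give
$$K^{\gamma-2l\eta}\ll K\|\nu^{*l}\|_2^2.$$
Take $l>2/\epsilon'+1$ and $\eta<\gamma/(5l)$. Then some $\nu'=\nu^{*l'}$ with $l'<l$ has $\|\nu'\|_2^2\ge K^{\gamma/2-1}$ and satisfies Shmerkin's hypothesis.

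The blocks $[i_s,i_{s+1})$ with $s\notin S$ then contain at least $(\gamma/2-\epsilon)k-O(D)$ levels. Every cell of $\mathcal B$ is within $3K^{\gamma/10}/H$ of some $\theta\in U(j,k,r)$. Ignore the top $\gamma k/10+O(D)$ levels. The remaining blocks outside $S$ contain at least $\gamma k/(5r)-O(n)$ levels active for $\theta$.

Use the decay of Lemma 4(1) on those blocks, and the factor $R_{i_s,i_{s+1}}$ on the blocks of $S$. There is no branching outside $S$, and Lemma 4(2) bounds the sum over the branches in each block of $S$. We obtain
$$|\tau_I|(\mathcal B)\ll C^n\rho^{\gamma k/(5r)}E(I),$$
with $C$ independent of $D$. This contradicts $|\tau_I|(\mathcal B)\gg2^{-\epsilon m}K^{-\eta}E(I)$. ∎

Let $G$ be the $(j',k',r)$-part of $F$. If the $j'$-tile of $x$ has type $a$ and starts at $s$, put
$$C_z(x)=\lambda^{-j'}\Big|\sum_h\tilde w_a(h)\overline{G(s+h+z)}\Big|.$$
For any interval $I$,
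$$\Big|\sum_{x\in I}G(x)\overline{G(x+z)}\Big|\ll\sum_{x\in I}C_z(x)+\lambda^{3j'}\|F\|_\infty^2.\tag{6}$$

**Proposition 12.** *In situations (a) and (b), $\mathbb E\,C_z(x)\ll_{B,r}\|F\|^2(k')^{-B}$.*

*Proof.* The quantity $C_z(x)$ is bounded by $O(1)$ correlations as in Lemma 11, each $O(\|F\|^2)$. They are taken at the points $y_{j-j'}\pm\ell_{j'}(w)$, with $w$ of bounded length. Apply Proposition 7. ∎

### 5.2 The other frequencies

Put $E(i,r)=\{\theta:a(\theta;i,i+r)=0\}$ and
$$q(f)=\inf_r\ \limsup_{i\to\infty}\ \nu_f(E(i,r))^{1/2}.$$
This is a continuous seminorm on $L^2(\mu)$. Let $\mathcal M$ be its kernel.

**Proposition 13.** *If $f\perp\mathcal M$, then $\int a(\theta;0,j)\,d\nu_f=o(j)$.*

*Proof.* We first show that the $(j',k',r)$-part $G$ of $F$ satisfies $q(G)^2\ll_r\|F\|^2/k'$.

Let $k$ be large. By Minkowski's theorem there is $v_0\in\Gamma\setminus\{0\}$, of norm at most $e^{Ck}$, on which all conjugates of $e_1$ other than $e_2,\bar e_2$ are at most $e^{-2k}$ in modulus. Taking the norm gives $|e_2(v_0)|\ge3$. Let $t,t'$ be independent and uniform in $[1,2e^k]$, and put $z=\ell_j((t-t')v_0)$. This is situation (b).

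Suppose $\theta\in E(j-r',2r')$ with $r'$ large. On this stretch the lift of $\xi_l(\theta)$ evolves linearly and stays bounded. So at level $j$ its coordinates are bounded, and they are as small as we wish for eigenvalues of modulus different from $1$. Hence $\mathbb E\,e(\theta z)\ge1/2$. Since $\mathbb E\,e(\theta z)\geq0$ for every $\theta$,
$$\nu_G(E(j-r',2r'))\le2\,\mathbb E\,|\langle T^zG,G\rangle|.$$
Now (6) and Proposition 12 give the claim.

Suppose the proposition is false. Choose $\theta$ according to $\nu_f$ and $i$ uniformly in $[0,j)$. Along a subsequence, the pattern of active levels seen from $i$ converges to a stationary process that is not almost surely empty. On its non-empty realizations, the density of inactive runs of length $r$ tends to $0$ as $r\to\infty$. So there are $r$ and $\eta>0$ such that, for every large $k'$, we have $\nu_f(U(j',k',r))\ge\eta$ for arbitrarily large $j'$.

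Approximate $f$ within $1/k'$ by a function $F$ of finite level. Take such a $j'$ and the corresponding part $G$. These functions $G$ are bounded in $L^2$, satisfy $q(G)\to0$, and have $\mathrm{Re}\langle G,f\rangle\ge\eta/2$. A weak limit lies in $\mathcal M$ and is not orthogonal to $f$, a contradiction. ∎

## 6 Bilinear sums

**Proposition 14.** *Let $\epsilon>0$, and let $\epsilon_1$ be small in terms of $\epsilon$. Fix $r$ and a function $F$ of finite level. Let $G$ be its $(j',\lfloor j'/3\rfloor,r)$-part, where $\lambda^{j'}\asymp N^{\epsilon_1}$. If $N^\epsilon\le M\le N^{1/3-\epsilon}$ and $\alpha_m,\beta_n$ are bounded, then*
$$\sum_{\substack{M\le m<2M\\ m\text{ prime}}}\ \sum_{N<mn\le2N}\alpha_m\beta_nG(mn)\ll_BN(\log N)^{-B}.$$

Put
$$N'=N/M,\quad\delta=(\log N)^{-2B},\quad L=\lfloor N^{\epsilon/10}\rfloor,\quad L_i=\lambda^i/M,\quad k=\lfloor(\log N)^{1/4}\rfloor.$$
Choose levels $j_\pm$ with $\lambda^{j_-}\asymp ML$ and $\lambda^{j_+}\asymp M^2N^\epsilon$. Note that $\lambda^{j_+}\le N'$. All variables $n$ satisfy $n\asymp N'$.

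### 6.1 Typical multipliers

If $Y_{j_+}(mn)=Y_{j_+}(mn_1)$ and $n\ne n_1$, then $m$ divides the distance between two distinct $j_+$-tiles. The divisor bound gives
$$\sum_{M\le m<2M}\#\{(n,n_1):Y_{j_+}(mn)=Y_{j_+}(mn_1)\}\ll M(N')^2\lambda^{-j_+}N^{o(1)}.\tag{7}$$

**Lemma 15.** *Let $|G_0|\le1$ depend only on $Y_{j_+}$. For all but $O(N^{1-c})$ pairs $(m,n)$ with $m$ prime, every interval $I\subset[0,L)$ satisfies*
$$\Big|\sum_{t\in I}G_0(m(n+t))-\frac1m\sum_{x\in m(n+I)}G_0(x)\Big|\ll N^{-c}L,$$
*where $m(n+I)$ denotes the dilated interval and $c=c(\epsilon)$.*

*Proof.* Put $R=\lfloor\sqrt L\rfloor$ and
$$\Delta_m(x)=\big|\mathbb E_{t<R}G_0(x+mt)-\mathbb E_{u<mR}G_0(x+u)\big|.$$
By (7), Cauchy–Schwarz and Markov's inequality, it suffices to show that $\sum_m\|\Delta_m\|^2\ll MN^{-c}$. With $D_R(\theta)=\mathbb E_{t<R}e(t\theta)$, we have
$$\|\Delta_m\|^2=\int|D_R(m\theta)|^2|1-D_m(\theta)|^2d\nu_{G_0}.$$
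The first factor is $O(1/R)$ unless $m\theta$ is within $R^{-1/2}$ of an integer. Suppose this happens for $MN^{-c}$ primes $m$. Vinogradov's lemma [GT, Lemma 3.2] gives $\theta=a/q+\beta$ with $q\le N^{Cc}$ and $|\beta|\le N^{Cc}R^{-1/2}/M$. These primes are coprime to $q$, so $q=1$ when $c$ is small. Then the second factor is $O(N^{-c})$. ∎

Let $j_-\le j\le j_+$, let $w$ be a word of bounded length with a marked letter, and let $\|v\|\le\lambda^{3k}$. Let $G_w(h)$ be the value of $G$ at position $h$ from the start of the marked tile, in a block of $j$-tiles spelling $w$. We put $G_w(h)=0$ where $w$ does not determine this value.

Apply Lemma 15 to $|G|^2$ and to the $N^{o(1)}$ functions $G(x)\overline{G_w(h_j(x)+\ell_j(v))}$. Normalizing them costs only $N^{3\epsilon_1}$. Call $n$ *regular* for $m$ if the conclusion holds for all of them. In that case
$$\mathbb E_{t<L}|G(m(n+t))|^2\ll1.\tag{8}$$

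Given a finite set $\Sigma\subset\mathbb R$ and $\epsilon_2>0$, call a level $i$ *resonant* for $(m,m',n)$ if, for some $s,s'\in\Sigma$,
$$\Big|\frac{s\lambda^i-h_i(mn)}m-\frac{s'\lambda^i-h_i(m'n)}{m'}\Big|\le\epsilon_2L_i.$$

**Lemma 16.** *Given $\Sigma$ and $\eta>0$, there is $\epsilon_2>0$ such that, apart from $O(MNe^{-ck})$ triples $(m,m',n)$, every range $[j,j+k]\subset[j_-,j_+]$ has fewer than $\eta k$ resonant levels.*

*Proof.* Split the range of $m'$ into boundedly many short intervals. Fix one of them, and fix $m$, $n$ and the range of levels. Resonance at level $i$ confines $h_i(m'n)/\lambda^i$ to $O(|\Sigma|^2)$ intervals of a fixed grid of mesh $\epsilon_2$. This event is contained in one that is decided by the $(i-p')$-tile, for a constant $p'$. Its conditional probability given the $i$-tile is $O(|\Sigma|^2\epsilon_2)$.

Treat the residue classes of $i$ modulo $p'$ separately and apply Azuma's inequality. Having $\eta k$ resonant levels then forces $m'n$ into a set $E$ of density $O(e^{-ck})$ in every interval of length $N^{3/4}$. The set $E$ is a union of intervals of length at least $M$. There are only $C^k\log N=N^{o(1)}$ possible sets $E$.

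It remains to show, for each $E$, that $\mathbb E_{m'}1_E(m'n)\ll e^{-ck}$ for all but $O(N^{-c}N')$ values of $n$. Enlarge $E$ by $2M$, so that $n$ may be treated as a real variable. Put $g(u)=1_E(e^u)$, with $E$ restricted to $x\asymp N$. Our average is the convolution of $g$ with the law of $-\log m'$.

Smooth this law over intervals of length $N^{-1/4}$. The smoothed average is $O(e^{-ck})$ everywhere. By Plancherel, the smoothing changes it by $O(N^{-c})$ in $L^2$:

- for $|t|\le N^{1/8}$, the smoothing multiplier is $1+O(N^{-1/8})$;
- for $N^{1/8}\le|t|\le N^2$, we have $\mathbb E_{m'}(m')^{it}\ll N^{-c}$ by van der Corput's estimates [IK, Chapter 8];
- for $|t|>N^2$, the $L^2$ mass of $\widehat g$ is $O(1/N)$, since $g$ has $O(N)$ jumps. ∎

The parameters $\Sigma$ and $\eta$ will be chosen independently of $m,m'$. Call a pair of primes $(m,m')$ *typical* if:

- the count in (7) for $m$ is at most $(N')^2\lambda^{-j_+}N^{\epsilon/10}$;
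- each of $m,m'$ has $O(N^{-c}N')$ irregular $n$;
- at most $\delta^2N'$ values of $n$ are exceptional in Lemma 16.

Apply Cauchy–Schwarz in $n$ to the sum of Proposition 14. The $O(N^{-c}M)$ multipliers with too many irregular $n$ are bounded trivially. The other atypical pairs number $O(\delta M^2)$ and are bounded by (8). So it suffices to prove that a typical pair satisfies
$$\Big|\sum_{n\in I}G(mn)\overline{G(m'n)}\Big|\le\delta N'$$
on every interval $I$ of the range of $n$.

Suppose not. Let $\mathcal N$ be the set of $n$, regular for $m$ and $m'$, such that
$$\big|\mathbb E_{t<L}G(m(n+t))\overline{G(m'(n+t))}\big|\ge c\delta.$$
By (8), $|\mathcal N|\gg\delta N'$.

### 6.2 Growth of entropy

Put $Z_i(n)=(Y_i(mn),Y_i(m'n))$, and let $P$ be uniform on $\mathcal N$. Typicality and the count of patterns give
$$H_P(Z_{j_+})\ge\log\lambda^{j_+}-\tfrac{\epsilon}{5}\log N,\qquad H_P(Z_{j_-})\le2\log\lambda^{j_-}+O(1).$$
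The difference is at least $\frac\epsilon2\log N$. Each level adds $O(1)$ to the entropy. So a positive proportion of the ranges of length $k$ carry conditional entropy $\gg k$.

Let $P_j$ be the law of $n+\tau$, where $n$ has law $P$ and $\tau$ is a sum of independent integers uniform in $[-L_i,L_i]$, for $j_-\le i\le j$. The entropy of $P_j$ increases with $j$, by $O(\log\log N)$ in total. We can therefore choose one of the above ranges $[j,j+k]$ with $H(P_{j+2k})-H(P_j)=o(1)$. We fix this $j$ from now on.

By Pinsker's inequality, $P_j$ is within $o(1)$ in total variation of a translate of $P_{j+2k}$. Hence **translations by $O(L_{j+k})$ change $P_j$ by $o(1)$.** Moreover $Z_{i+1}(n)$ and $\tau$ determine $Z_i(n+\tau)$ for $i\ge j$, and symmetrically. Thus
$$H_{P_j}(Z_{j+k}\mid Z_j)\ge H_P(Z_{j+k-1}\mid Z_{j+1})\gg k.$$
For any constant $p$, a proportion $\gg1$ of the levels $i\in[j+\sqrt k,j+k-p]$ therefore satisfy
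$$H_{P_j}(Z_{i+p}\mid Z_i)\gg p,\tag{9}$$
with constants independent of $p$.

### 6.3 One sequence branches and the other does not

For an eigenvalue $\alpha$ with $1<|\alpha|<\lambda$, put $\chi(v)=\alpha^{-j}\ell_j(v_\alpha)$. Call $(n,n_1)$ a *move of level $i$* if
$$h_j(mn_1)-h_j(mn)=\ell_j(v),\qquad h_j(m'n_1)-h_j(m'n)=\ell_j(v'),$$
where
$$\|v\|\le\lambda^{2k},\qquad\|v'\|\le k^C,\qquad j^{-1}|\alpha|^{i-j}\le|\chi(v)|\le j^C|\alpha|^{i-j}.$$

**Lemma 17.** *After possibly exchanging $m$ and $m'$, there are $\alpha$ and $\gg k$ levels $i\in[j+\sqrt k,j+k]$ with the following property. Some random pair, whose two marginals are within $o(1)$ of $P_j$, is a move of level $i$ with probability $\gg1$.*

*Proof.* Take $i$ satisfying (9). Choose $n,n_1$ with law $P_j$, conditionally independent given the same value of $Z_i$.

Read the word of $i$-tiles around $mn$ from the start of the tile of $mn$. It has a two-sided profile, which we normalize to vanish at $0$ and restrict to $[-4\lambda^p,4\lambda^p]$. Let $D$ be its difference with the profile around $mn_1$. Define $D'$ in the same way for $m'$. These functions belong to a finite family depending only on $p$.

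By Lemma 3, given $Z_i$ and the two profiles on $[-\lambda^p,\lambda^p]$, the variable $Z_{i+p}$ has $O(1)$ possible values, independently of $p$. Fix $p$ large. Then (9) shows that, with probability $\gg1$, one of $D,D'$ is not identically zero on $[-\lambda^p,\lambda^p]$.

Let $\Sigma$ be the finite set of endpoints of the maximal intervals around $0$ on which members of the family vanish. Choose $\eta$ small in Lemma 16. Since $P_j$ has point masses at most $1/|\mathcal N|$, the exceptional $n$ have probability $O(\delta)$. So for $\gg k$ of our levels, the preceding event occurs without resonance with probability $\gg1$.

The time $t$ corresponds to the arguments
$$s=(h_i(mn)+mt)/\lambda^i,\qquad s'=(h_i(m'n)+m't)/\lambda^i.$$
Follow time in a direction in which one of the differences leaves zero. Without resonance, one of them, say $D$, does so at least $\epsilon_2L_i$ before the other.

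In this stretch of time $D'=0$, while some component $D_\alpha$ is not identically zero. The expression $\alpha^{-i}\ell_i(D(s)_\alpha)$ is a polynomial in $i$ with coefficients continuous in $s$. By the definition of $\Lambda$, it is non-zero when $D(s)_\alpha\neq0$. Consider its highest coefficient that does not vanish identically on the stretch. On a subinterval of $\gg L_i$ times this coefficient is bounded away from $0$, so the polynomial has modulus between $c$ and $i^C$.

At such a time, let $v$ be the difference of the vectors of the two words of $j$-tiles traversed from the common $i$-tile, for $m$. Define $v'$ likewise for $m'$. With a suitable sign, $\ell_j(v)$ and $\ell_j(v')$ are the differences of positions in the definition of a move. They are $O(\lambda^j)$, so (1) gives $e_1(v),e_1(v')=O(1)$. Up to sign,
$$v^u=A^{i-j}D(s+o(1))+O(1),\qquad(v')^u=O(1).$$
Each traversed word is a sum of $O(k)$ vectors $A^la$ with $l\le k+O(1)$. Its components for eigenvalues of modulus at most $1$ are therefore $O(k^C)$. Since $i-j\ge\sqrt k$, the pair $(n+t,n_1+t)$ is a move.

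Finally choose $t$ uniformly in $[-CL_{i+p},CL_{i+p}]$, independently of $n,n_1$. The marginals remain within $o(1)$ of $P_j$. The pigeonhole principle fixes $\alpha$ and the order of $m,m'$. ∎

### 6.4 End of the proof of Proposition 14

Choose levels $i_1<\dots<i_l$ from Lemma 17, spaced by $C\log j$ with $C$ large, with $l\gg k/\log j$. Define subsets of $\mathbb Z^2$ by
$$\mathcal K_s=\Big\{(\ell_j(v),\ell_j(v')):\|v\|\le s\lambda^{2k},\ \|v'\|\le sk^C,\ |\chi(v)|\le\frac{|\alpha|^{i_s-j}}{3j}\Big\}.$$
Let $\mathcal K$ be defined in the same way with $s=k$ and no condition on $\chi$. For $S\subset\mathbb Z^2$, let $S(n)$ be the set of $n_1$ whose point $(h_j(mn_1),h_j(m'n_1))$ differs from that of $n$ by an element of $S$.

For a move $(n,n_1)$ of level $i_s$ with $s<l$, the sets $\mathcal K_s(n)$ and $\mathcal K_s(n_1)$ are disjoint by Lemma 2. Both lie in $\mathcal K_{s+1}(n)\cap\mathcal K_{s+1}(n_1)$. So at one of the two points, the $P_j$-mass at least doubles from $\mathcal K_s$ to $\mathcal K_{s+1}$. For each $s$ this has probability $\gg1$.

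Consequently there is a set $\mathcal G$ with $P_j(\mathcal G)\gg1$ on which
$$P_j(\mathcal K_1(n))\le2^{-cl}P_j(\mathcal K(n)),\qquad\Pr\nolimits_\tau(n-\tau\in\mathcal N)\ge\delta^2.\tag{10}$$
The second condition fails only on a set of probability $O(\delta)$.

The set $\mathcal K+\mathcal K$ is covered by $O(1)$ sets whose differences lie in $\mathcal K$. By Fubini,
$$\int_{\mathcal G}\frac{P_j((\mathcal K+\mathcal K)(n))}{P_j(\mathcal G\cap\mathcal K(n))}\,dP_j(n)\ll1.$$
Choose $n_*\in\mathcal G$ where the integrand is $O(1)$. Let $Q$ be $P_j$ conditioned on $\mathcal G\cap\mathcal K(n_*)$. Then $Q(\mathcal K_1(n))\ll2^{-cl}$ on the support of $Q$.

By Lemma 2, points of this support whose values $h_j(mn)$ lie in an interval of length $|\alpha|^{j/2}/2$ have the same $\chi$-coordinate. They are covered by $k^{O(1)}$ sets $\mathcal K_1(n)$. Now condition $Q$ on the most likely value of $Y_j(m'n)$ and of the bounded word of $j$-tiles around $mn$. This costs a factor $k^{O(1)}$. Afterwards, $h_j(mn)$ falls in any interval of length $|\alpha|^{j/2}/2$ with probability at most $\exp(-k^{0.9})$.

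The differences of the values $h_j(mn)$ are numbers $\ell_j(v)$ with $\|v\|\le e^{Ck}$. Any $\mathrm{rank}(\Lambda)+1$ such vectors satisfy an integer relation with coefficients at most $e^{Ck}$. So the moduli of the non-zero differences lie in $O(1)$ windows $[y,ye^{Ck}]$.

The largest $Q$-mass of an interval of length $y$ can change only within these windows. Across one of them, taken above $|\alpha|^{j/2}/2$, it grows by a factor $\exp(ck^{0.9})$. Condition $Q$ on a heaviest interval at the top of that window. The variable $h_j(mn)$ now satisfies (a) at some level $j_1$ with $cj\le j_1\le j+O(1)$. This requires $j'\le j_1/2$, which holds for $\epsilon_1$ small.

For fixed $\tau$, the vector $b=(G(m'(n-\tau+t)))_{t<L}$ is the same for all $n$ in the support of $Q$. Put $a_n=(G(m(n-\tau+t)))_{t<L}$, and use the normalized scalar product. If $n-\tau\in\mathcal N$, then $|\langle a_n,b\rangle|\gg\delta$ and $\|b\|\ll1$. Cauchy–Schwarz and (10) give a point $n$ of the support such that
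$$\mathbb E_{n_1\sim Q}\,\mathbb E_\tau\,1_{n-\tau\in\mathcal N}\,|\langle a_n,a_{n_1}\rangle|\gg\delta^6.\tag{11}$$

All the $n_1$ have the same surrounding word of $j$-tiles. So $a_{n_1}$ is obtained from $a_n$ by translating the argument of $G$ by $z=\text{const}+h_j(mn_1)$.

Cut the window at the boundaries of the $j$-tiles. Since $n-\tau$ is regular, the average over multiples of $m$ may be replaced by the average over all integers of the window, with error $O(N^{-c})$. Apply (6). The variable $\tau$ is $O(L_j)$ and has point masses $O(1/L_j)$. Hence the left side of (11) is
$$\ll\mathbb E_z\,\mathbb E_{|x-mn|\le C\lambda^j}\,C_z(x)+N^{-c}.$$
By Proposition 12 on each $j_1$-tile, this is smaller than every power of $1/\log N$. This contradicts (11) and proves Proposition 14. ∎

## 7 Proof of the theorem

A continuous function is uniformly close to one of finite level, except near tile boundaries. By Proposition 6(2), we may assume that $f$ has finite level and $|f|\le1$. It suffices to treat the primes of $(N,2N]$. We choose $\epsilon$, then $\epsilon_3$, then $\eta$, each small in terms of the preceding ones.

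### 7.1 The main term

Let $W_1\le N^{C\epsilon_3}$ be a positive power of $W$ that kills every element of $\mathcal E$ with denominator at most $N^{4\epsilon_3}$. For a function $F$, let $\bar F(n)$ be the average of $F(n+W_1t)$ over $0\le t<N^{1-6\epsilon_3}/W_1$. Put $F^\flat=F-\bar F$.

Gallagher's theorem [G, Theorem 7] gives the following. In every interval of length $N^{1-7\epsilon_3}$ inside $(N,2N]$, the primes are equidistributed among the reduced classes modulo $W_1$, with relative error $O(e^{-c/\epsilon_3})+o(1)$. No exceptional character intervenes, since the real characters modulo powers of $W$ have bounded conductor.

On each class in such an interval, $\bar f$ varies by $O(N^{-\epsilon_3})$. Therefore
$$\sum_p\bar f(p)=\frac W{\varphi(W)\log N}\sum_{(n,W)=1}f(n)+O\Big(\big(e^{-c/\epsilon_3}+o(1)\big)\frac N{\log N}\Big).$$
It remains to show that $\sum_pf^\flat(p)\ll\epsilon N/\log N$.

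### 7.2 The sieve

We follow [DFI]. Put $y=N^{\epsilon^2}$ and $w=N^{1/3-\epsilon}$, and let $1_w$ denote the indicator of $w$-rough integers. The indicator of the primes equals
$$1_w(n)-\sum_{w\le p\le N^{1/2-2\epsilon},\ p\mid n}1_w(n/p),$$
up to an error of total size $O(\epsilon N/\log N)$. The error comes from products of two primes near $N^{1/2}$ and products of three primes near $N^{1/3}$.

Apply Buchstab's identity once to each $1_w$, down to $1_y$. This gives two kinds of terms.

The first terms are $1_{d\mid n}1_y(n/d)$, where $d=1$ or $d$ is one of the above primes. Use the fundamental lemma of the sieve [IK, Chapter 6] with level $N^\epsilon$. Proposition 6(1) applies to every translate of $f$. The sum of $f^\flat$ over $n$ coprime to $W$ is $O(N^{1-6\epsilon_3})$. So these terms contribute $O(e^{-1/\epsilon}\epsilon^{-2}N/\log N)$.

In the other terms, $n$ is written with a prime factor $m\in[y,w)$, and a cofactor is required to be $m$-rough. Split the range of $m$ into intervals of ratio $1+(\log N)^{-10}$. Replace $m$ in the roughness condition by the lower endpoint. The error is $O(N(\log N)^{-9})$.

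We obtain a weight $c(n)\ll\epsilon^{-2}$ on $(N,2N]$, supported on $y$-rough integers. It is a sum of $O((\log N)^{11})$ bilinear forms to which Proposition 14 applies, with $\epsilon^2$ in place of $\epsilon$. We must bound $\sum c(n)f^\flat(n)$.

If $V$ depends only on $Y_j$ with $\lambda^j\ll N^{1-\epsilon_3}$, Proposition 6(2) gives
$$\sum_n|c(n)V(n)|\ll\epsilon^{-2}\epsilon_3^{-1}\|V\|\,N/\log N.\tag{12}$$

Decompose $f$ along $\mathcal M\oplus\mathcal M^\perp$ and take conditional expectations on a large level. We get $f=F_1+F_2$, where $F_1,F_2$ have finite level and are within $\eta$ of $\mathcal M$ and $\mathcal M^\perp$ respectively.

### 7.3 The two components

Choose $r$ with $\limsup_i\nu_{F_1}(E(i,r))\le2\eta^2$. Let $G$ be the part of $F_1$ defined in Proposition 14. By Markov's inequality, $\|F_1-G\|\ll\eta$ for large $N$. Proposition 14 holds for every translate of $G$, so $\sum c(n)G^\flat(n)=o(N/\log N)$. The remainder $(F_1-G)^\flat$ is bounded by (12).

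For $F_2$, take $j$ with $\lambda^j\asymp N^{1-2\epsilon_3}$. By Lemma 5(1), there is $\eta'>0$ such that $\Omega=\{\theta:a(\theta;0,j)\le\eta'j\}$ is covered by $O(N^{\epsilon_3})$ intervals of length $\lambda^{-j}$. By Proposition 13, its complement has $\nu_{F_2}$-mass $O(\eta^2)$.

Let $\mathfrak M$ be the union of the arcs of radius $N^{-1+5\epsilon_3}$ around the rationals of denominator at most $N^{4\epsilon_3}$. On the arcs centred in $\mathcal E$, the multiplier of $F\mapsto F^\flat$ is $O(N^{-\epsilon_3})$.

Each other centre has $\gg1/\epsilon_3$ active levels between the scales $N^{8\epsilon_3}$ and $N^{1/2}$, by Lemma 5(2). The centres are $N^{-8\epsilon_3}$-separated. By Lemma 4, their arcs have total $\nu_{F_2}$-mass $O(\rho^{c/\epsilon_3})$.

Let $\psi$ be the Fejér kernel of degree $N^{1-\epsilon_3}$ convolved with the indicator of the $\lambda^{-j}$-neighbourhood of $\Omega\setminus\mathfrak M$. Put $G_2=\psi(T)F_2^\flat$. Then
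$$\|F_2^\flat-G_2\|\ll\eta+\rho^{c/\epsilon_3}+o(1),$$
and (12) applies to this difference.

Finally, write $\sum c(n)G_2(n)$ as a Fourier integral, truncating $F_2^\flat$ to $[0,3N]$. Within $N^{-1+4\epsilon_3}$ of the centres of $\mathfrak M$, we have $\psi\ll N^{-3\epsilon_3}$. Elsewhere, Vinogradov's bilinear estimate [IK, Chapter 13] gives $\widehat c(\theta)\ll N^{1-2\epsilon_3}(\log N)^C$. Since $\|\psi\|_2^2\ll N^{-1+3\epsilon_3}$, Cauchy–Schwarz gives
$$\sum c(n)G_2(n)\ll N^{1-\epsilon_3/2}(\log N)^C.$$

Altogether,
$$\sum_pf^\flat(p)\ll\big(\epsilon+\epsilon^{-2}\epsilon_3^{-1}(\eta+\rho^{c/\epsilon_3})+o(1)\big)\frac N{\log N}.$$
This is $O(\epsilon N/\log N)$ by our choice of parameters, and Theorem 1 follows. ∎

## 8 Open problems and perspectives

### 8.1 Pisot and Salem eigenvalues

The conjugate $\lambda_2$ is used twice. It makes the offsets of Section 4 separate, and it makes the growth of entropy in Section 6 produce large displacements. When $\lambda$ is Pisot or Salem, these displacements may stay bounded or grow slowly, and our argument gives no conclusion.

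### 8.2 Error terms

The proof gives no rate of convergence. Proposition 13 rests on a compactness argument, and Lemma 2 on the subspace theorem. We do not know whether a power of $N$ can be saved.

## References

[ADM] B. Adamczewski, M. Drmota, C. Müllner, (Logarithmic) densities for automatic sequences along primes and squares, Trans. Amer. Math. Soc. 375 (2022).

[B] J. Bourgain, On the correlation of the Moebius function with rank-one systems, J. Anal. Math. 120 (2013).

[BS] A. Bufetov, B. Solomyak, On the modulus of continuity for spectral measures in substitution dynamics, Adv. Math. 260 (2014).

[CV] S. Chang, J. Verwee, Terminal blocks of primes in Pisot numeration systems, arXiv:2610.10026.

[D] F. Durand, A characterization of substitutive sequences using return words, Discrete Math. 179 (1998).

[DFI] W. Duke, J. Friedlander, H. Iwaniec, Equidistribution of roots of a quadratic congruence to prime moduli, Ann. of Math. 141 (1995).

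[DMS] M. Drmota, C. Müllner, L. Spiegelhofer, Primes as sums of Fibonacci numbers, arXiv:2109.04068.

[DT] J.-M. Dumont, A. Thomas, Systèmes de numération et fonctions fractales relatifs aux substitutions, Theoret. Comput. Sci. 65 (1989).

[E] J.-H. Evertse, On sums of S-units and linear recurrences, Compositio Math. 53 (1984).

[G] P. X. Gallagher, A large sieve density estimate near σ = 1, Invent. Math. 11 (1970).

[GT] B. Green, T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, Ann. of Math. 175 (2012).

[H] B. Host, Valeurs propres des systèmes dynamiques définis par des substitutions de longueur variable, Ergodic Theory Dynam. Systems 6 (1986).

[IK] H. Iwaniec, E. Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.

[JRS] A. del Junco, M. Rahe, L. Swanson, Chacon's automorphism has minimal self-joinings, J. Anal. Math. 37 (1980).

[Mo] B. Mossé, Reconnaissabilité des substitutions et complexité des suites automatiques, Bull. Soc. Math. France 124 (1996).

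[MR] C. Mauduit, J. Rivat, Sur un problème de Gelfond : la somme des chiffres des nombres premiers, Ann. of Math. 171 (2010).

[Mü] C. Müllner, Automatic sequences fulfill the Sarnak conjecture, Duke Math. J. 166 (2017).

[Q] M. Queffélec, Substitution Dynamical Systems: Spectral Analysis, Lecture Notes in Math. 1294.

[Ra] M. Ratner, Horocycle flows, joinings and rigidity of products, Ann. of Math. 118 (1983).

[Ro] E. A. Robinson, On uniform convergence in the Wiener–Wintner theorem, J. London Math. Soc. 49 (1994).

[S1] P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, Geom. Funct. Anal. 24 (2014).

[S2] P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, Ann. of Math. 189 (2019).
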